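# The Riesz transform on intrinsic Lipschitz graphs: the first Heisenberg group is the only obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riesz transform of a Carnot group is $L^2$-bounded on all intrinsic Lipschitz graphs of codimension one if and only if the group does not have the first Heisenberg group $\mathbb H^1$ as a graded quotient. In particular, it is bounded on all such graphs in $\mathbb H^n$, $n\ge2$. The same condition characterizes the groups in which all such graphs satisfy the strong geometric lemma. We also show, in every Carnot group, that the strong geometric lemma for a graph implies boundedness on that graph. This answers a question of Chousionis, Li and Young. The main tool is a quantitative linearization, whose main term also appears in the cylinder blow-up of Hoffman and Jaye.

## 1. Introduction

### Setting

Let $G$ be a Carnot group of homogeneous dimension $Q\ge3$, and put $s=Q-1$. We identify $G$ with its Lie algebra $V_1\oplus\dots\oplus V_\kappa$ by the exponential map, and fix an inner product, with norm $|\cdot|$, that makes the layers orthogonal. Let $\pi:G\to V_1$ be the projection, and let $\delta_t$ ($t\neq0$) be the automorphism equal to $t^i$ on $V_i$. Write
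$$q^t=tq,\qquad X_q\Phi(p)=\tfrac{d}{dt}\Phi(pq^t)\big|_{t=0}.$$
Balls refer to the Carnot–Carathéodory distance $d$, and $\|p\|=d(0,p)$. A *vertical hyperplane* is the preimage under $\pi$ of an affine hyperplane.

Let $Y\in V_1$ be a unit vector and $0<\lambda\le1$. A set $\Gamma\subset G$ is a *$\lambda$-graph* if it meets every line $pY^{\mathbb R}$ exactly once and
$$\operatorname{dist}(xY^t,\Gamma)\ge\lambda|t|\qquad(x\in\Gamma,\ t\in\mathbb R).$$
This is the usual cone condition. As $Y$ and $\lambda$ vary, one obtains exactly the entire *intrinsic Lipschitz graphs* of codimension one [FS]. For $p=1,2$ put
$$\beta_p(x,r)=\inf_{P}\Big(r^{-s}\int_{\Gamma\cap B(x,r)}\Big(\frac{\operatorname{dist}(y,P)}r\Big)^p d\mathcal H^s(y)\Big)^{1/p},$$
where $P$ runs over vertical hyperplanes. The *strong geometric lemma* is the estimate
$$\int_0^R\int_{\Gamma\cap B(x_0,R)}\beta_p(x,r)^2\,d\mathcal H^s(x)\frac{dr}r\le CR^s\qquad(x_0\in\Gamma,\ R>0).\tag{SGL$_p$}$$

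A smooth function $K$ on $G\setminus\{0\}$ is an *admissible kernel* if the functions $r^sK\circ\delta_r$, $r>0$, are bounded in every $C^m$ norm on $\{1/2<\|p\|<2\}$, and one of the following holds:

- $K$ is *horizontally odd*: $K\circ\delta_{-1}=-K$;
- $K(p^{-1})=-K(p)$;
- $K$ is homogeneous of degree $-s$ and has integral zero over $P\cap\{1<\|p\|<2\}$ for every vertical hyperplane $P$ through $0$.

We say that $K$ is *bounded on $\Gamma$* if the operators
$$f\mapsto\int_{\{y\in\Gamma:\ r<d(\cdot,y)\le R\}}K(y^{-1}\,\cdot\,)f(y)\,d\mathcal H^s(y)$$
are bounded on $L^2(\mathcal H^s|_\Gamma)$, uniformly in $r<R$. By standard Calderón–Zygmund theory, the maximal truncations are then bounded on $L^p$ for $1<p<\infty$.

Let $(e_i)$ be an orthonormal basis of $V_1$. The sub-Laplacian $\sum X_{e_i}^2$ has a unique fundamental solution $E_G$ that is homogeneous of degree $2-Q$ [Fo]. The *Riesz kernel* is $(X_{e_i}E_G)_i$. Uniqueness gives $E_G\circ\delta_{-1}=E_G$, so its components are horizontally odd and admissible.

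### Previous results

In $\mathbb R^n$ the Riesz transform is bounded on Lipschitz graphs, by work of Calderón, Coifman–McIntosh–Meyer and Coifman–David–Meyer. Chousionis and Mattila [CM] raised the boundedness problem in Heisenberg groups, in connection with removable sets for Lipschitz harmonic functions.

The known positive results need more than Lipschitz regularity:

- Chousionis, Fässler and Orponen [CFO] treated compactly supported $C^{1,\alpha}$ graphs in $\mathbb H^1$.
- Fässler and Orponen treated graphs in $\mathbb H^1$ whose vertical oscillation satisfies a Dini condition [FO1], and all horizontally odd kernels on Lipschitz flags [FO2].
- Chousionis, Li and Zhang [CLZ] treated $C^{1,\alpha}$ graphs, with conditions at infinity, in groups of step two.

Chousionis, Li and Young proved (SGL$_2$) for intrinsic Lipschitz graphs in $\mathbb H^n$, $n\geq 2$ [CLY1]. In $\mathbb H^1$ they showed that the strong geometric lemma fails, and they constructed an intrinsic Lipschitz graph on which the Riesz transform is unbounded [CLY2]. They asked there whether (SGL$_1$) for a graph in $\mathbb H^1$ implies boundedness. In the opposite direction, Hoffman and Jaye [HJ] proved that boundedness of all horizontally odd admissible kernels on a $(2n+1)$-Ahlfors regular set in $\mathbb H^n$ implies (SGL$_2$).

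To my knowledge, boundedness on all intrinsic Lipschitz graphs was not known in any non-abelian Carnot group.

### New results

**Theorem A.** *The following are equivalent.*

1. *There is no surjective homomorphism $G\to\mathbb H^1$ commuting with dilations.*
2. *Every intrinsic Lipschitz graph in $G$ satisfies* (SGL$_2$).
3. *Every admissible kernel is bounded on every intrinsic Lipschitz graph in $G$.*
4. *The Riesz kernel is bounded on every intrinsic Lipschitz graph in $G$.*

*When these hold, the bounds depend only on $G$, $\lambda$ and the kernel.*

Condition 1 holds whenever no form $\xi([\cdot,\cdot])$, $\xi\in V_2^*$, has rank two on $V_1$. Examples are $\mathbb H^n$ for $n\ge2$, all H-type groups other than $\mathbb H^1$, and all complex Carnot groups, of any step, regarded as real groups.

**Theorem B.** *In any Carnot group $G$ with $Q\ge3$, every admissible kernel is bounded on every intrinsic Lipschitz graph that satisfies* (SGL$_1$).

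This answers the question from [CLY2]. Together with [HJ], it shows that an intrinsic Lipschitz graph in $\mathbb H^1$ satisfies the strong geometric lemma if and only if all horizontally odd admissible kernels are bounded on it.

**Corollary C.** *Suppose $G$ satisfies condition 1, for example $G=\mathbb H^n$ with $n\ge2$. A closed set that meets an intrinsic Lipschitz graph in positive $\mathcal H^s$ measure is not removable for Lipschitz harmonic functions.*

Indeed, [CLZ] prove the following in every Carnot group. If a nonzero measure $\nu$ satisfies $\nu(B(p,r))\le Cr^s$, its support has locally finite $\mathcal H^s$ measure, and the Riesz transform is bounded on $L^2(\nu)$, then $\operatorname{supp}\nu$ is not removable. Apply this to $\mathcal H^s$ restricted to the intersection.

### Method

The cylinder blow-up of [HJ], which originates in [JNT], stretches an almost flat set by $1/\beta$ in the normal direction. In the limit the set becomes the graph of a function $F$ over a vertical plane, and a Littlewood–Paley piece of a singular integral becomes the translation-invariant linear operator
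$$F\mapsto\int\big(F(wq)-F(w)\big)k(q)\,dq.\tag{1.1}$$
Hoffman and Jaye bound $\beta$ by showing that only affine functions are annihilated by all these operators.

We obtain the same operator from a Taylor expansion, keeping its $O(\beta^2)$ error. After a modification of the kernel, (1.1) is the divergence of a flux that vanishes on affine functions. The flux is therefore independent of the approximating plane, up to $O(\beta^2)$, so neighbouring fluxes cancel. This replaces the antisymmetry used in Euclidean quasiorthogonality arguments such as Tolsa's [To]. Linearization about planes was also used in [CLY2], to obtain lower bounds.

Theorem B is proved in Sections 3–5. Section 6 proves the implication 1⇒2 of Theorem A, and Section 7 proves 4⇒1.

## 2. Preliminaries

Fix a $\lambda$-graph $\Gamma$ and put $\Lambda=1+1/\lambda$. Implicit constants may depend on $G$, $\lambda$ and the kernel bounds.

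### Graphs and planes

Define $h(xY^t)=t$ for $x\in\Gamma$. Since $\lambda|h|\le\operatorname{dist}(\cdot,\Gamma)$, the set $\Gamma$ is closed and $h$ is locally bounded. The graph of $h$ is then closed, so $h$ is continuous.

A *height function* is a function $\ell(p)=\langle a,\pi p\rangle-c$ with $a\in V_1$ and $\langle a,Y\rangle=1$. Put
$$P_\ell=\{\ell=0\},\qquad\Pi_\ell(p)=pY^{-\ell(p)}\in P_\ell .$$
When $c=0$ we write $P_a$ and $\Pi_a$. The plane $P_a$ is a normal subgroup. Put $\Pi=\Pi_Y$.

Let $\mu$ be the measure on $\Gamma$ that $\Pi$ carries to Lebesgue measure on $P_Y$. It is characterized by
$$\int_G\Phi=\int_\Gamma\int_{\mathbb R}\Phi(xY^t)\,dt\,d\mu(x).\tag{2.1}$$
Left translations and dilations $\delta_r$, $r>0$, preserve the class of $\lambda$-graphs. They transform $\mu$ in the natural way, with a factor $r^s$ for dilations.

Each $P_\ell$ is itself a graph. We call its measure $\sigma_\ell$, or $\sigma_a$ when $c=0$. The bijection $\Pi_\ell:\Gamma\to P_\ell$ carries $\mu$ to $\sigma_\ell$. The measure $\sigma_a$ is a bi-invariant Haar measure on $P_a$, and $\sigma_\ell$ is its left translate by any point of $P_\ell$.

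Suppose $0\in\Gamma$, and write $x\in\Gamma$ as $\Pi(x)Y^t$. Then $|t|\le\|x\|$ and $\lambda|t|\le\|\Pi x\|$, so
$$\tfrac12\|\Pi x\|\le\|x\|\le\Lambda\|\Pi x\|.\tag{2.2}$$
It follows that $\mu(B(x,r))\approx r^s$ for all $x\in\Gamma$ and $r>0$. Hence $\mu\approx\mathcal H^s|_\Gamma$, and we may work with $\mu$ throughout. Also, by (2.2) and the equivalence of norms on the affine functions on $P_Y$,
$$|v|+|c|\lesssim\int_{B(0,1)}|\langle v,\pi y\rangle-c|\,d\mu(y)\qquad(v\in V_1,\ v\perp Y,\ c\in\mathbb R).\tag{2.3}$$
This applies to the difference of any two height functions.

### Flatness coefficients

For $x\in\Gamma$ let
$$b(x,r)^2=\min_{\ell(x)=0}\ r^{-s-2}\int_{B(x,r)}\ell^2\,d\mu,$$
where $\ell$ runs over height functions. The competitor $a=Y$ shows that $b\lesssim1$. By (2.3) the minimum is attained, and minimizers satisfy $|a|\le M=M(G,\lambda)$. Put
$$\mathfrak c(\Gamma)=\sup_{x_0\in\Gamma,\,n\in\mathbb Z}\ 2^{-ns}\sum_{j\le n}\int_{B(x_0,2^n)}b(x,2^j)^2\,d\mu(x).$$

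**Lemma 1.** *The conditions* (SGL$_1$), (SGL$_2$) *and $\mathfrak c(\Gamma)<\infty$ are equivalent, with comparable constants.*

*Proof.* We have $\beta_1\lesssim\beta_2\lesssim b$, and $\beta_p(x,r)\lesssim\beta_p(x,r')$ for $r\le r'\le2r$. So it suffices to bound $\mathfrak c(\Gamma)$ assuming (SGL$_1$).

Let $\ell_{x,j}$ minimize $\int_{B(x,2^j)}|\ell|\,d\mu$ among all height functions. We claim that the minimum is $\lesssim2^{j(s+1)}\beta_1(x,2^j)$. Take $x=0$, $j=0$, and write the distance to a vertical hyperplane as $|\langle\nu,\pi y\rangle-c|$ with $|\nu|=1$. If $|\langle\nu,Y\rangle|$ exceeds a small constant, divide by $\langle\nu,Y\rangle$ to get a height function. Otherwise (2.3) shows that the integral of the distance is $\gtrsim1$, and $\ell=\langle Y,\pi\,\cdot\rangle$ does as well up to a constant. This proves the claim.

If $y\in\Gamma\cap B(x,2^{j})$, then (2.3), applied on $B(y,2^j)$, gives
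$$|\ell_{x,j+1}(y)-\ell_{y,j}(y)|\lesssim2^j\beta_1(x,2^{j+1}),\qquad|\ell_{y,j}(y)|\lesssim2^j .$$
Put $\tilde\beta_j=\sum_{i\le j+1}2^{i-j}\beta_1(\cdot,2^i)$. Telescoping over the scales at $y$ yields
$$|\ell_{x,j+1}(y)|\lesssim2^j\big(\tilde\beta_j(x)+\tilde\beta_j(y)\big).$$
Using $\ell_{x,j+1}-\ell_{x,j+1}(x)$ as a competitor, we get
$$b(x,2^j)^2\lesssim\tilde\beta_j(x)^2+2^{-js}\int_{B(x,2^j)}\tilde\beta_j^2\,d\mu .$$
Since $\tilde\beta_j^2\lesssim\sum_{i\le j+1}2^{i-j}\beta_1(\cdot,2^i)^2$, integrating and summing finishes the proof. ∎

### Oscillation coefficients

The next coefficient is a version of Wilson's intrinsic square function [Wi]. For $g\in L^2_{\rm loc}(\mu)$ let
$$\gamma_g(x,r)=\sup_\Phi\ r^{-s}\Big|\int g\Phi\,d\mu\Big|,$$
where $\Phi:\Gamma\to[-1,1]$ is $1/r$-Lipschitz, vanishes outside $B(x,r)$, and satisfies $\int\Phi\,d\mu=0$.

Write $\|\Phi\|_{\rm Lip}$ for the sum of the supremum norm and the Lipschitz constant. Fix $R\ge1$. Suppose $\Phi$ and $\chi\geq0$ vanish outside $B(x,R)$, with $\|\chi\|_{\rm Lip}\lesssim1$ and $\int\chi\,d\mu\gtrsim1$. Put $\langle g\rangle_\chi=\int g\chi\,d\mu/\int\chi\,d\mu$. Then
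$$\Big|\int(g-\langle g\rangle_\chi)\Phi\,d\mu\Big|\lesssim_R\|\Phi\|_{\rm Lip}\,\gamma_g(x,R),\tag{2.4}$$
because the integral is the pairing of $g$ with the mean-zero function $\Phi-\chi\int\Phi\,d\mu/\int\chi\,d\mu$.

**Lemma 2.** *If $\mathcal N_j\subset\Gamma$ is $2^{j-1}$-separated for each $j\in\mathbb Z$, then*
$$\sum_j\sum_{x\in\mathcal N_j}2^{js}\gamma_g(x,R2^j)^2\lesssim_R\|g\|_{L^2(\mu)}^2.$$

*Proof.* Choose a test function $\Phi_{j,x}$ for each coefficient. For $k\le j$, the cancellation of $\Phi_{k,y}$ gives
$$\Big|\int\Phi_{j,x}\Phi_{k,y}\,d\mu\Big|\lesssim2^{k-j}2^{ks}.$$
The integral vanishes unless $d(x,y)\le2R2^j$. Each $x\in\mathcal N_j$ has $O(2^{(j-k)s})$ such partners $y\in\mathcal N_k$, and each $y$ has $O(1)$ partners $x$. Using $2|cc'|\le c^2+c'^2$, we obtain
$$\Big\|\sum c_{j,x}\Phi_{j,x}\Big\|_{L^2(\mu)}^2\lesssim\sum2^{js}c_{j,x}^2$$
for finite sums. The lemma follows by duality. ∎

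## 3. Creating vanishing moments

Let $\mathcal K$ be the space of $\varphi\in C_c^\infty(G)$ with $\int\varphi\,d\sigma_a=0$ for all $a$. A family in $C_c^\infty(G)$ is *bounded* if its supports lie in a fixed ball and it is bounded in every $C^m$ norm. Put $D\varphi=2^{-s}\varphi\circ\delta_{1/2}$. The operator $D$ preserves $\mathcal K$.

Call $\varphi\in\mathcal K$ *balanced* if
$$\int\mathsf p\,X_Y\varphi\,d\sigma_a=0\tag{3.1}$$
for all $a$ and all polynomials $\mathsf p$ of ordinary degree at most two. The next lemma is a form of Richardson extrapolation.

**Lemma 3.** *Let $(\varphi_j)_{j\in\mathbb Z}$ be a bounded sequence in $\mathcal K$. There are bounded sequences $(\varphi_j')$ and $(\theta_j)$, with every $\varphi_j'$ balanced, such that*
$$D^j\varphi_j=D^j\varphi_j'+D^{j+1}\theta_{j+1}-D^j\theta_j .\tag{3.2}$$

*Proof.* Let $(M_n)$ be condition (3.1) for all $a$ and all polynomials with $\mathsf p\circ\delta_t=t^n\mathsf p$. It suffices to arrange $(M_0),\dots,(M_{2\kappa})$.

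Every $\varphi\in\mathcal K$ satisfies $(M_1)$. Indeed, on $P_a$ such a polynomial equals $\langle v,\pi q\rangle$ for some $v\perp Y$. The map $q\mapsto qY^{t\langle v,\pi q\rangle}$ is the restriction of $\Pi_{a-tv}$ to $P_a$. Hence
$$\int\varphi\big(qY^{t\langle v,\pi q\rangle}\big)\,d\sigma_a(q)=0,$$
and we differentiate at $t=0$.

Now let $n\ne1$ and $c=2^{1-n}$. Scaling gives, for $\mathsf p$ homogeneous of degree $n$,
$$\int\mathsf p\,X_Y(Df)\,d\sigma_a=2^{n-1}\int\mathsf p\,X_Yf\,d\sigma_a .$$
So $f-cDf$ satisfies $(M_n)$ for every $f$. Put
$$f_j=\sum_{i\ge0}c^i\varphi_{j-i}\quad\text{if }c<1,\qquad f_j=-\sum_{i\ge1}c^{-i}\varphi_{j+i}\quad\text{if }c>1.$$
This is a bounded sequence in $\mathcal K$, and $f_j-cf_{j-1}=\varphi_j$. Therefore (3.2) holds with $\varphi_j'=f_j-cDf_j$ and $\theta_j=cf_{j-1}$.

The $\varphi_j'$ satisfy $(M_n)$, as well as every condition $(M_{n'})$ satisfied by all the $\varphi_j$. Apply this step for $n=0,2,3,\dots,2\kappa$ in turn, and add the resulting sequences $\theta_j$. ∎

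## 4. The quantitative linearization

Let $\varphi$ belong to a bounded family of balanced functions. Put $\varphi_Y=X_Y\varphi$ and
$$A_\varphi(x)=\int\varphi(x^{-1}y)\,d\mu(y).$$
Given a height function $\ell=\langle a,\pi\,\cdot\rangle-c$, define $F:P_\ell\to\mathbb R$ by $F(\Pi_\ell y)=\ell(y)$ for $y\in\Gamma$. Thus $\Gamma=\{wY^{F(w)}:w\in P_\ell\}$.

Define the *linearization*
$$L_\ell(p)=\int_{P_a}F(\Pi_\ell(p)q)\,\varphi_Y(q)\,d\sigma_a(q)=\int_\Gamma\varphi_Y\big(\Pi_\ell(p)^{-1}\Pi_\ell(y)\big)\,\ell(y)\,d\mu(y).$$
For a smooth 1-form $\omega$ on $G$ whose support has bounded image under $\Pi$, define the *flux*
$$J_\ell(\omega)=-\int_{P_\ell}\int_{P_a}\int_0^1\omega_w(X_q)\,F(wq^t)\,\varphi_Y(q)\,dt\,d\sigma_a(q)\,d\sigma_\ell(w).\tag{4.1}$$
Both definitions are invariant under simultaneous left translation of all the data.

For the next lemma assume $0\in\Gamma$. Put $R_0=6\Lambda$ and $\mathcal T=\{p:\|\Pi p\|\le5\}$. By (2.2), points of $\Gamma\cap\mathcal T$ have norm at most $5\Lambda$. Call $\ell$ *tame* if $|a|\le M$ and $|c|\le2MR_0$.

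**Lemma 4.** *There is $R_1\geq R_0$, depending only on $G$, $\lambda$ and the bounded family, with the following property. Let $\ell,\ell'$ be tame, and let $\varepsilon,\varepsilon'$ be their norms in $L^2(B(0,R_1),\mu)$.*

*(a) For $x\in\Gamma\cap\mathcal T$ we have $|A_\varphi(x)-L_\ell(x)|\lesssim\ell(x)^2+\varepsilon^2$. On $B(0,R_0)$ we have $\|L_\ell\|_{\rm Lip}\lesssim\varepsilon$.*

*(b) If $\psi$ is smooth, supported in $\mathcal T$, and constant on the lines $pY^{\mathbb R}$, then $\int\psi L_\ell\,d\mu=J_\ell(d\psi)$.*

*(c) If $\omega$ is supported in $\mathcal T$ and has $C^1$ norm at most one on $B(0,R_1)$, then*
$$|J_\ell(\omega)|\lesssim\varepsilon,\qquad|J_\ell(\omega)-J_{\ell'}(\omega)|\lesssim\varepsilon^2+\varepsilon'^2 .$$

*Proof.* By (2.2), the bijection $\Pi_\ell:\Gamma\to P_\ell$ and its inverse send bounded sets to bounded sets, uniformly over tame $\ell$. Consequently every integration below takes place over a fixed bounded set. We choose $R_1$ so that $B(0,R_1)$ contains all the points involved.

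(a) With $w=\Pi_\ell x$,
$$A_\varphi(x)=\int_{P_a}H\big(F(w),F(wq),q\big)\,d\sigma_a(q),\qquad H(t,t',q)=\varphi(Y^{-t}qY^{t'}).$$
We may restrict $q$ to a fixed bounded set containing $\operatorname{supp}\varphi$. There $F(w)$ and $F(wq)$ are bounded, and Taylor's formula gives
$$H(t,t',q)=\varphi(q)+t\,\partial_tH(0,0,q)+t'\varphi_Y(q)+O(t^2+t'^2).$$
The first term has integral zero. Conjugation by $Y^t$ is a unipotent linear map of $P_a$, so $\int H(t,t,q)\,d\sigma_a$ does not depend on $t$. Hence $\int\partial_tH(0,0,q)\,d\sigma_a=-\int\varphi_Y\,d\sigma_a$, and
$$A_\varphi(x)=\int\big(F(wq)-F(w)\big)\varphi_Y(q)\,d\sigma_a(q)+O\big(\ell(x)^2+\varepsilon^2\big).$$
The main term is the blow-up operator (1.1). It equals $L_\ell(x)$ because $\int\varphi_Y\,d\sigma_a=0$.

For the Lipschitz bound, differentiate the second formula for $L_\ell$ under the integral and apply Cauchy–Schwarz. On bounded sets the Euclidean distance is $\lesssim d$.

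(b) Fix $q\in P_a$. Right translation by $q^t$ preserves $\sigma_\ell$. Integrating in $w$ against $\sigma_\ell$, we therefore have
$$\begin{aligned}\int\psi(w)\big(F(wq)-F(w)\big)&=\int\big(\psi(wq^{-1})-\psi(w)\big)F(w)\\&=-\int_0^1\!\!\int X_q\psi(wq^{-t})F(w)\,dt\\&=-\int_0^1\!\!\int X_q\psi(w)F(wq^t)\,dt .\end{aligned}$$
Multiply by $\varphi_Y(q)$ and integrate in $q$. Since $\int\psi L_\ell\,d\mu=\int\psi L_\ell\,d\sigma_\ell$, this gives (b).

(c) Changing variables in (4.1) gives $J_\ell(\omega)=\int\ell\,\Theta_\ell\,d\mu$, where
$$\Theta_\ell(y)=-\int_{P_a}\int_0^1\omega_{\Pi_\ell(y)q^{-t}}(X_q)\,\varphi_Y(q)\,dt\,d\sigma_a(q).$$
On $\Gamma$ this function is bounded and vanishes outside $B(0,R_1)$. This proves the first estimate.

Write $q=\Pi_a(z)$ with $z\in P_Y$, so that $d\sigma_a(q)$ becomes Lebesgue measure $dz$. The integrand is then Lipschitz in $(a,c)$. Together with (2.3), this gives
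$$\|\Theta_\ell-\Theta_{\ell'}\|_{L^\infty(\mu)}\lesssim|a-a'|+|c-c'|\lesssim\varepsilon+\varepsilon'.$$

Next, $\alpha=\ell-\ell'$ is constant on the lines $pY^{\mathbb R}$. So $\int\alpha\,\Theta_\ell\,d\mu$ is the right side of (4.1) with $F(wq^t)$ replaced by
$$\alpha(wq^t)=\alpha(w)+t\langle a-a',\pi q\rangle .$$
For fixed $w$ and $t$, the product $\omega_w(X_q)\alpha(wq^t)$ is a polynomial of degree at most two in $q$. By (3.1), $\int\alpha\,\Theta_\ell\,d\mu=0$. Therefore
$$|J_\ell(\omega)-J_{\ell'}(\omega)|=\Big|\int\ell'\,(\Theta_\ell-\Theta_{\ell'})\,d\mu\Big|\lesssim\varepsilon'(\varepsilon+\varepsilon').\qquad∎$$

## 5. Proof of Theorem B

**Proposition 5.** *Let $(\varphi_j)$ be a bounded sequence in $\mathcal K$, and put $A_j=A_{D^j\varphi_j}$. If $B=B(x_0,2^n)$ with $x_0\in\Gamma$, and $j_0\le j_1\le n$, then*
$$\int_B\Big|\sum_{j=j_0}^{j_1}A_j\Big|\,d\mu\lesssim(1+\mathfrak c(\Gamma))\,\mu(B).$$

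*Proof.* The extra terms in (3.2) telescope, and $|A_{D^j\theta_j}|\lesssim1$. So we may assume that all $\varphi_j$ are balanced. Fix a power of two $R\ge R_1+3R_0$ and a function $g$ with $|g|\le\mathbf 1_B$. We first estimate $\int gA_j\,d\mu$ for a single $j$, and rescale so that $j=0$.

*Step 1: a partition of unity.* Take a maximal $1$-separated set $\{z_i\}\subset\Gamma$. Choose $x_i\in\Gamma\cap B(z_i,1/4)$ with
$$b_i^2:=b(x_i,R)^2\lesssim\int_{B(z_i,1/4)}b(y,R)^2\,d\mu(y).\tag{5.1}$$
The points $x_i$ are $1/2$-separated, and the balls $B(x_i,2)$ cover $\Gamma$. Let $\ell_i$ be a minimizer for $b(x_i,R)$, and put $\gamma_i=\gamma_g(x_i,R)$.

Fix a smooth $\zeta:P_Y\to[0,1]$ that equals one on $\{\|w\|\le4\}$ and is supported in $\{\|w\|<5\}$. The functions $\zeta_i(p)=\zeta(\Pi(x_i^{-1}p))$ are constant on the lines $pY^{\mathbb R}$. By (2.2), their sum is locally finite and satisfies $1\le\sum\zeta_i\lesssim1$ on $\Gamma$, and hence on all of $G$. Put $\psi_i=\zeta_i/\sum_k\zeta_k$.

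Write $i\sim k$ if the supports of $\psi_i$ and $\psi_k$ meet. In that case they meet on $\Gamma$, so $d(x_i,x_k)<2R_0$. Each $i$ therefore has boundedly many neighbours. The forms
$$\omega_{ik}=\psi_k\,d\psi_i-\psi_i\,d\psi_k$$
satisfy $\omega_{ki}=-\omega_{ik}$ and $\sum_{k\sim i}\omega_{ik}=d\psi_i$.

Translate $x_i$ to the origin. Then $\psi_i$ and $\omega_{ik}$ are supported in $\mathcal T$, with uniformly bounded $C^1$ norms on $B(0,R_1)$. For $k\sim i$, the function $\ell_k$ is tame, and its norm in $L^2(B(0,R_1),\mu)$ is $\lesssim b_k$. So Lemma 4 applies.

*Step 2: the oscillating part.* Put $g_i=\langle g\rangle_{\psi_i}$ and write
$$\int gA_0\,d\mu=\sum_i\int(g-g_i)\psi_iA_0\,d\mu+\sum_ig_i\int\psi_iA_0\,d\mu .$$
Lemma 4(a) gives $\int\psi_i|A_0-L_{\ell_i}|\,d\mu\lesssim b_i^2$, and $\|\psi_iL_{\ell_i}\|_{\rm Lip}\lesssim b_i$ on $\Gamma$. By (2.4),
$$\Big|\int(g-g_i)\psi_iA_0\,d\mu\Big|\lesssim b_i^2+b_i\gamma_i .$$

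*Step 3: the means.* Put $c_{ik}=J_{\ell_i}(\omega_{ik})$. Lemma 4 gives
$$\int\psi_iA_0\,d\mu=\sum_{k\sim i}c_{ik}+O(b_i^2),\qquad|c_{ik}|\lesssim b_i,\qquad|c_{ik}+c_{ki}|\lesssim b_i^2+b_k^2 .$$
The last estimate holds because $c_{ik}+c_{ki}=J_{\ell_i}(\omega_{ik})-J_{\ell_k}(\omega_{ik})$. Also $|g_i-g_k|\lesssim\gamma_i$ for $k\sim i$, by (2.4) with $\Phi=\psi_k$. Summing over ordered pairs,
$$2\sum_{i\sim k}g_ic_{ik}=\sum_{i\sim k}(g_i-g_k)c_{ik}+\sum_{i\sim k}g_k(c_{ik}+c_{ki}).$$
Combining these facts with Step 2, we obtain
$$\Big|\int gA_0\,d\mu\Big|\lesssim\sum_{i:\ \operatorname{dist}(x_i,B)\le3R_0}(b_i^2+b_i\gamma_i).$$

*Step 4: summing over scales.* Undo the rescaling, and let $\mathcal N_j$ be the set of points $x_i$ chosen at scale $2^j$. For $j\le n$,
$$\Big|\int gA_j\,d\mu\Big|\lesssim\sum_{x\in\mathcal N_j\cap B(x_0,C2^n)}2^{js}\Big(b(x,R2^j)^2+b(x,R2^j)\,\gamma_g(x,R2^j)\Big).$$
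The balls in (5.1) are disjoint. So the first terms, summed over $j\le n$, contribute $\lesssim\mathfrak c(\Gamma)\mu(B)$. By Cauchy–Schwarz and Lemma 2, the second terms contribute
$$\lesssim(\mathfrak c(\Gamma)\mu(B))^{1/2}\|g\|_{L^2(\mu)}\le\mathfrak c(\Gamma)^{1/2}\mu(B).$$
Take the supremum over $g$. ∎

We use the $T1$ theorem of David, Journé and Semmes on spaces of homogeneous type [DH, Theorem 1.18]. It bounds the $L^2$ norm of an operator $T$ with a standard kernel in terms of the kernel constants, the BMO norms of $T1$ and $T^*1$, and the weak boundedness constant. Weak boundedness means that $|\langle T\Phi,\Psi\rangle|\lesssim r^s$ whenever $\Phi,\Psi$ are supported in a ball of radius $r$, are bounded by one, and have $\alpha$-Hölder constant at most $r^{-\alpha}$. Here $\alpha\in(0,1]$ is fixed.

*Proof of Theorem B.* By Lemma 1, $\mathfrak c(\Gamma)<\infty$. Let $K$ be admissible. Take $\chi\in C_c^\infty(G)$ that depends only on $|p|$ and equals one near $0$. Put
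$$\varphi_j=(\chi-\chi\circ\delta_2)\,D^{-j}K .$$
This is a bounded sequence in $\mathcal K$. In the first two cases of admissibility, this is because $\delta_{-1}$ and inversion preserve $\chi$ and each $\sigma_a$. In the third case it follows from polar coordinates on $P_a$, since
$$\int_0^\infty\big(\chi(\delta_rp)-\chi(\delta_{2r}p)\big)\frac{dr}r=\log2\qquad(p\ne0).$$

The sums $\sum_{j=j_0}^{j_1}D^j\varphi_j$ are smooth truncations of $K$. A sharp truncation differs from one of them by two kernels, each bounded by $Cr^{-s}\mathbf 1_{B(0,r)}$ for some $r$. Such kernels give uniformly bounded operators by Schur's test. Passing to adjoints, it suffices to bound
$$T=\sum_{j=j_0}^{j_1}T_j,\qquad T_jf(x)=\int D^j\varphi_j(x^{-1}y)f(y)\,d\mu(y),$$
uniformly in $j_0,j_1$.

The kernel of $T_j$ is supported where $d(x,y)\lesssim2^j$. It has size $O(2^{-js})$ and Lipschitz constant $O(2^{-j(s+1)})$ in each variable. So $T$ has a standard kernel, uniformly.

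Let $B$ be a ball of radius $2^n$ centred on $\Gamma$. We have $T_j1=A_j$, and for $j>n$ the oscillation of $A_j$ on $B$ is $O(2^{n-j})$. With Proposition 5 this gives $\|T1\|_{\rm BMO}\lesssim1+\mathfrak c(\Gamma)$. Inversion preserves $\mathcal K$, so the same bound holds for $T^*1$.

Finally, let $\Phi,\Psi$ be test functions for weak boundedness on $B$. The scales $j>n$ contribute $\lesssim\sum_{j>n}2^{-js}\mu(B)^2\lesssim\mu(B)$ to $\langle T\Phi,\Psi\rangle$. For $j\le n$ we have $|T_j\Phi-\Phi A_j|\lesssim2^{(j-n)\alpha}$. Proposition 5 now gives $|\langle T\Phi,\Psi\rangle|\lesssim(1+\mathfrak c(\Gamma))\mu(B)$, and the $T1$ theorem applies. ∎

## 6. The strong geometric lemma

In this section $G$ satisfies condition 1 of Theorem A. We prove that $\mathfrak c(\Gamma)\lesssim1$. As in [HJ], the plan is to control flatness by Littlewood–Paley coefficients. Here they are the coefficients of the horizontal normal.

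The first lemma says that $G$ is *hypergenerated* in the terminology of [LNPV].

**Lemma 6.** *Every hyperplane $U\subset V_1$ through $0$ generates the Lie algebra $U\oplus V_2\oplus\dots\oplus V_\kappa$.*

*Proof.* Fix $v\in V_1\setminus U$. Suppose a nonzero $\xi\in V_2^*$ vanishes on $[U,U]$. Define $\alpha_1,\alpha_2\in V_1^*$ by $\alpha_1|_U=0$, $\alpha_1(v)=1$ and $\alpha_2=\xi([v,\cdot])$. Then
$$\xi([x,y])=\alpha_1(x)\alpha_2(y)-\alpha_1(y)\alpha_2(x)\qquad(x,y\in V_1).$$
This form is nonzero, so $\alpha_1$ and $\alpha_2$ are independent. The map $(\alpha_1,\alpha_2,\xi)$, extended by zero to the higher layers, is then a graded homomorphism onto $\mathbb H^1$. This is excluded, so $[U,U]=V_2$.

Let $\mathfrak h$ be the subalgebra generated by $U$. The derivation $\operatorname{ad}v$ maps $U$ into $V_2\subset\mathfrak h$, so it preserves $\mathfrak h$. Thus $\mathbb Rv+\mathfrak h$ is a subalgebra containing $V_1$, and hence is the whole algebra. ∎

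Let $\Omega=\{h>0\}$ be the region above $\Gamma$.

**Lemma 7.** *There is $N:\Gamma\to V_1$ with $|N|\lesssim1$ and $\langle N,Y\rangle=1$ such that*
$$\int_\Omega X_v\Phi=-\int\Phi\,\langle v,N\rangle\,d\mu\qquad(v\in V_1,\ \Phi\in C_c^\infty(G)).$$

*Proof.* By (2.1), $X_Y\mathbf 1_\Omega=\mu$ as distributions.

Let $v\in V_1$ satisfy $d(v,Y)<\lambda$. For $x\in\Gamma$ and $t\neq0$, the point $xv^t$ lies in $B(xY^t,\lambda|t|)$. This ball is connected and misses $\Gamma$, so $h(xv^t)$ has the sign of $t$. On a line $pv^{\mathbb R}$ that misses $\Gamma$, the sign of $h$ is constant. Hence $\mathbf 1_\Omega$ is nondecreasing on every line $pv^{\mathbb R}$, and $X_v\mathbf 1_\Omega\ge0$.

It follows that $\mu\pm cX_u\mathbf 1_\Omega\ge0$ for all unit vectors $u\in V_1$, with $c=c(G,\lambda)>0$. So $X_u\mathbf 1_\Omega$ has a bounded density with respect to $\mu$, and this density is linear in $u$. ∎

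**Proposition 8.** *There are $C$ and $R\geq 1$, depending only on $G$ and $\lambda$, such that the following holds. If $0\in\Gamma$ and $m\ge1$, then*
$$b(0,1)^2\le C4^{-m}\Big(b(0,2^{-m})^2+\int_{B(0,1)}b(y,2^{-m})^2\,d\mu(y)\Big)+C_m\,\gamma_N(0,R)^2,$$
*where $C_m$ depends also on $m$.*

*Proof.* Let $a=\langle N\rangle_\chi$, where $\chi=(1-\|\cdot\|)_+$. Then $|a|\lesssim1$, and $\ell=\langle a,\pi\,\cdot\rangle$ is a height function. Put $\gamma=\gamma_N(0,R)$, with $R$ to be chosen, and let $\rho=2^{-m}/\Lambda^2$.

Fix a smooth $\eta\ge0$ supported in $B(0,1)$, with $\int\eta=1$, $\eta(0)>0$ and $\eta(q^{-1})=\eta(q)$. Put
$$\eta_\rho=\rho^{-Q}\eta\circ\delta_{1/\rho},\qquad u(p)=\int_\Omega\eta_\rho(p^{-1}x)\,dx .$$

*Step 1: $u$ is almost a function of $\ell$.* We claim that
$$|u(p)-u(p')|\le C_m\gamma\qquad\text{if }\ell(p)=\ell(p')\text{ and }p,p'\in B(0,1+|a|).\tag{6.1}$$

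Let $(f_i)$ be an orthonormal basis of $P_a$. By Lemma 6, each $X_{f_i}$ is a linear combination of products $X_{v_1}\cdots X_{v_n}$, where $1\le n\le\kappa$ and the $v_l$ are unit vectors in $V_1\cap a^\perp$. The coefficients can be bounded uniformly in $a$. Indeed, a basis of brackets remains a basis when $a/|a|$ is perturbed, and the sphere is compact.

Since $\langle v_1,N\rangle=\langle v_1,N-a\rangle$, Lemma 7 and (2.4) give
$$\Big|\int_\Omega X_{f_i}\Psi\Big|\lesssim\|\Psi\|_{C^\kappa}\,\gamma\qquad(\Psi\in C_c^\infty(B(0,R))).\tag{6.2}$$

Now let $z=p'p^{-1}\in P_a$ and $\Psi_t(x)=\eta_\rho(p^{-1}z^{-t}x)$ for $0\le t\le1$. We can fix $R$, independently of $m$, so that all these functions are supported in $B(0,R)$. We have $\partial_t\Psi_t=-Z\Psi_t$, where $Z$ is the right-invariant vector field generated by $z$.

Since $P_a$ is an ideal, $Z=\sum c_iX_{f_i}$, where the polynomials $c_i(x)$ are the coordinates of $\operatorname{Ad}(x^{-1})z$. The fields $Z$ and $X_{f_i}$ are divergence free, so $\sum X_{f_i}c_i=0$. Therefore $Z\Psi_t=\sum X_{f_i}(c_i\Psi_t)$. Applying (6.2) and integrating in $t$ proves (6.1).

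*Step 2: $u$ crosses the value $1/2$ near $\Gamma$.* Let $y\in\Gamma$ and $p=yY^t$. If $|t|\ge\rho/\lambda$, then $B(p,\rho)$ misses $\Gamma$. In that case $u(p)=1$ for $t>0$, and $u(p)=0$ for $t<0$. For $|t|<\rho/\lambda$ we claim that
$$\operatorname{sgn}(t)\big(u(yY^t)-\tfrac12\big)\ge c\,\frac{|t|}\rho-C\,b(y,2^{-m}).\tag{6.3}$$

Let $\ell'=\langle a',\pi\,\cdot-\pi y\rangle$ be a minimizer for $b(y,2^{-m})$. Define $u'$ as $u$, with $\{\ell'>0\}$ in place of $\Omega$. Then
$$u'(p)=\int_{\{q:\ t+\rho\langle a',\pi q\rangle>0\}}\eta(q)\,dq .$$
The function $\eta$ is even and positive near $0$, and $1\le|a'|\le M$. Hence $\operatorname{sgn}(t)(u'(p)-\frac12)\ge c|t|/\rho$.

On a line $xY^{\mathbb R}$ with $x\in\Gamma$, the sets $\Omega$ and $\{\ell'>0\}$ differ by an interval of length $|\ell'(x)|$. If this line meets $B(p,\rho)\subset B(y,\Lambda\rho)$, then $d(x,y)<\Lambda^2\rho=2^{-m}$. So (2.1) gives
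$$|u(p)-u'(p)|\lesssim\rho^{-Q}\int_{B(y,2^{-m})}|\ell'|\,d\mu\lesssim b(y,2^{-m}).$$
This proves (6.3).

*Step 3: conclusion.* Let $y\in\Gamma\cap B(0,1)$ and $t=\ell(y)/2$. The function $\ell$ takes the same value at $Y^t$ and at $yY^{-t}$. By (6.1),
$$|u(Y^t)-u(yY^{-t})|\le C_m\gamma .$$
If $|t|\ge\rho/\lambda$, the left side equals one, so $|t|\lesssim1\le C_m\gamma$. Otherwise, add (6.3) for the pairs $(0,t)$ and $(y,-t)$. In both cases we obtain
$$|\ell(y)|\le C\rho\big(b(0,2^{-m})+b(y,2^{-m})\big)+C_m\gamma .$$
Since $\ell(0)=0$, squaring and integrating over $B(0,1)$ proves the proposition. ∎

*Proof that $\mathfrak c(\Gamma)\lesssim1$.* Let $\mathcal N_j$ be a maximal $2^j$-separated subset of $\Gamma$. If $x'\in\mathcal N_j$ and $d(x,x')<2^j$, then $\gamma_N(x,R2^j)\lesssim\gamma_N(x',2R2^j)$. Lemma 2, applied to $N\mathbf 1_{B(x_0,4R2^n)}$, therefore gives
$$\sum_{j\le n}\int_{B(x_0,2^n)}\gamma_N(x,R2^j)^2\,d\mu(x)\lesssim2^{ns}.\tag{6.4}$$

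Define $S_L$ as $\mathfrak c(\Gamma)$, but with the sum restricted to $n-L\le j\le n$. It is finite because $b\lesssim1$. Apply Proposition 8 at each point $x$ and scale $2^j$, integrate, and use Fubini's theorem and (6.4). This gives
$$\sum_{j=n-L}^n\int_{B(x_0,2^n)}b(x,2^j)^2\,d\mu\le C4^{-m}\sum_{j=n-L-m}^{n-m}\int_{B(x_0,2^{n+1})}b(x,2^j)^2\,d\mu+C_m2^{ns}.$$
On the right, the terms with $j\ge n+1-L$ sum to at most $2^{(n+1)s}S_L$. There are at most $m+1$ other terms, each $O(2^{ns})$. Thus
$$S_L\le C4^{-m}S_L+C_m,$$
with $C$ independent of $m$, and with both constants independent of $L$. Fix $m$ so that $C4^{-m}\le1/2$, and let $L\to\infty$. ∎

## 7. Proof of Theorem A

Section 6 and Lemma 1 give 1⇒2. Theorem B gives 2⇒3, and 3⇒4 is immediate. It remains to show that if condition 1 fails, then so does condition 4.

We use the following theorem [CLY2, Theorem 1.1]: there is an intrinsic Lipschitz graph $\Gamma_0\subset\mathbb H^1$ on which the Riesz kernel $\mathcal R_0$ of $\mathbb H^1$ is not bounded. Say that $\Gamma_0$ is a $\lambda$-graph in direction $Y_0$, with measure $\mu_0$.

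Let $\tau:G\to\mathbb H^1$ be a graded surjective homomorphism. Every invertible linear map of the first layer of $\mathbb H^1$ extends to a graded automorphism. So we may assume that $V_1$ has an orthonormal basis $(e_i)$ such that $\tau e_1=Y_0$ and $\tau e_2$ are orthonormal, and $\tau e_i=0$ for $i\ge3$. Then $\tau$ is $1$-Lipschitz, and $\Gamma=\tau^{-1}(\Gamma_0)$ is a $\lambda$-graph in direction $e_1$.

Let $\tau_*$ denote integration over the cosets of $\ker\tau$, normalized so that $\int_G\Phi=\int_{\mathbb H^1}\tau_*\Phi$. The group $\ker\tau$ has homogeneous dimension $Q-4$. By (2.1), $\int\Phi\,d\mu=\int\tau_*\Phi\,d\mu_0$.

*Step 1: the Riesz kernel descends.* Put $\mathcal R=(X_{e_1}E_G,X_{e_2}E_G)$. By homogeneity, the integrals defining $\tau_*E_G$ and $\tau_*\mathcal R$ converge locally uniformly away from $0$. The function $\tau_*E_G$ is homogeneous of degree $-2$, and its horizontal gradient is $\tau_*\mathcal R$.

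Composition with $\tau$ intertwines the two sub-Laplacians. Take $\phi\in C_c^\infty(\mathbb H^1)$ and the cutoff $\chi$ from Section 5, and test the equation for $E_G$ against $(\phi\circ\tau)(\chi\circ\delta_{1/L})$. The terms in which the cutoff is differentiated are $O(L^{2-Q}L^{-1}L^{Q-4})$, so they vanish as $L\to\infty$. Hence $\tau_*E_G$ is the homogeneous fundamental solution on $\mathbb H^1$, and $\tau_*\mathcal R=\mathcal R_0$.

The function $\tau_*((1-\chi)\mathcal R)$ is locally bounded. So $\tau_*(\chi\mathcal R)-\mathcal R_0\mathbf 1_{\{\|\cdot\|\le1\}}$ is bounded and compactly supported. For $r<R$ put
$$K=(\chi\circ\delta_{1/R}-\chi\circ\delta_{1/r})\,\mathcal R .$$
By scaling,
$$\big|\tau_*K-\mathcal R_0\mathbf 1_{\{r<\|\cdot\|\le R\}}\big|\lesssim r^{-3}\mathbf 1_{B(0,Cr)}+R^{-3}\mathbf 1_{B(0,CR)}.\tag{7.1}$$

*Step 2: operator bounds descend.* This is a transference argument in the style of Calderón and Coifman–Weiss. We argue componentwise. Let $T_K$ be the operator with kernel $K(y^{-1}x)$ on $L^2(\mu)$, and define $T_{\tau_*K}$ on $L^2(\mu_0)$ in the same way. Choose $L_0$ with $\operatorname{supp}K\subset B(0,L_0)$.

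Put $v_L=\tau_*\mathbf 1_{B(0,L)}$. By the triangle inequality, $L^{4-Q}v_L$ converges locally uniformly to a positive constant as $L\to\infty$. For $f,g\in C_c(\Gamma_0)$ let
$$f_L=(f\circ\tau)\mathbf 1_{B(0,L)},\qquad g_L=(g\circ\tau)\mathbf 1_{B(0,L+L_0)}.$$
Integrating over the fibres gives
$$|\langle T_{\tau_*K}(v_Lf),g\rangle|=|\langle T_Kf_L,g_L\rangle|\le\|T_K\|\,\|v_L^{1/2}f\|_{L^2(\mu_0)}\,\|v_{L+L_0}^{1/2}g\|_{L^2(\mu_0)}.$$
Divide by $L^{Q-4}$ and let $L\to\infty$. We obtain $\|T_{\tau_*K}\|\le\|T_K\|$.

If the Riesz kernel of $G$ were bounded on $\Gamma$, then $\|T_K\|$ would be bounded uniformly in $r$ and $R$. By (7.1) and Schur's test, $\mathcal R_0$ would be bounded on $\Gamma_0$. This contradicts the choice of $\Gamma_0$ and completes the proof. ∎
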